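# Amenable groups without finite decomposition complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated alternating full group of a minimal Cantor system never has finite decomposition complexity (FDC). It also fails weak FDC, straight FDC and asymptotic property C. The examples include amenable groups and groups of intermediate growth. This answers negatively the question of Guentner, Tessera and Yu whether every countable amenable group has FDC, and shows that property A implies none of these four properties. We also prove that Thompson's group $F$ has none of them.

## 1. Introduction

A family of metric spaces is *bounded* if the diameters of its members are uniformly bounded. For families $\mathcal X,\mathcal Y$, write $\mathcal X\xrightarrow{c,R}\mathcal Y$ if every member of $\mathcal X$ is covered by $c$ collections ("colours") of subspaces belonging to $\mathcal Y$, such that distinct subspaces of one colour are at distance $>R$.

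* The families with **FDC** form the smallest class that contains the bounded families and has the following closure property: if for every $R$ there is $\mathcal Y$ in the class with $\mathcal X\xrightarrow{2,R}\mathcal Y$, then $\mathcal X$ is in the class [GTY1].
* **Weak FDC** is defined in the same way, with $2$ replaced by a number $c$ that may depend on $\mathcal X$ but not on $R$ [GTY2].
* A space $X$ has **straight FDC** if for all $R_1<R_2<\cdots$ there is a chain $\{X\}\xrightarrow{2,R_1}\mathcal X_1\to\cdots\xrightarrow{2,R_n}\mathcal X_n$ with $\mathcal X_n$ bounded [DZ].
* A space $X$ has **asymptotic property C** if for all $R_1<R_2<\cdots$ it is covered by finitely many bounded families $\mathcal U_1,\dots,\mathcal U_n$, with distinct members of $\mathcal U_i$ at distance $>R_i$ [Dr].

Countable groups carry proper left-invariant metrics.

### Previous results

FDC implies the stable Borel conjecture for closed aspherical manifolds. It holds for groups of finite asymptotic dimension, countable linear groups and elementary amenable groups [GTY1, GTY2]. Both FDC and asymptotic property C imply straight FDC. For spaces of bounded geometry, all four properties imply Yu's property A [GTY2, DZ].

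To our knowledge, the only groups previously known to fail any of the four were groups without property A, such as Gromov's monsters. The following questions were open.

1. Does every countable amenable group have FDC? See [GTY2, Question 5.1.3], which singles out Grigorchuk's groups of intermediate growth.
2. Does property A imply FDC, or at least straight FDC? See the introduction of [DZ].
3. Does Thompson's group $F$ have FDC or straight FDC? See the introductions of [Go] and [Da].

For the third question, a negative answer was known for the non-proper word metric of an infinite generating set [WC].

### New results

We answer all three questions negatively, by proving the following stronger property.

**Definition.** A metric space $X$ is *indecomposable* if there is a strictly increasing function $\rho:\mathbb N\to(0,\infty)$ for which there is no chain
$$
\{X\}=\mathcal X_0\xrightarrow{c_1,\ \rho(c_1)}\mathcal X_1\xrightarrow{c_2,\ \rho(c_1c_2)}\cdots\xrightarrow{c_n,\ \rho(c_1\cdots c_n)}\mathcal X_n \tag{1}
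$$
with $n\ge0$, all $c_i\ge2$, and $\mathcal X_n$ bounded. A countable group is *indecomposable* if it is so for every proper left-invariant metric.

Chains restrict to subspaces, so a countable group with an indecomposable subgroup is indecomposable.

**Lemma 1.1.** *An indecomposable space has none of the four properties above.*

*Proof.* Taking $R_i=\rho(2^i)$ excludes straight FDC, hence also FDC and asymptotic property C.

For weak FDC, call a family *good* if, for every $m\ge1$, it starts a finite chain ending in a bounded family whose $i$-th step has parameters $c_i\ge 2$ and $\rho(mc_1\cdots c_i)$. Bounded families are good, and good families have the closure property defining weak FDC. So every family with weak FDC is good. Taking $m=1$ would give a chain (1). ∎

Let $\mathsf A(\mathfrak G)$ denote Nekrashevych's alternating full group, recalled in Section 3.

**Theorem A.** *Let $\mathfrak G$ be a minimal étale groupoid of germs on the Cantor set, for example the groupoid of germs of a minimal group action. If $\mathsf A(\mathfrak G)$ is finitely generated, then it is indecomposable.*

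**Corollary.** *The following finitely generated amenable groups have none of FDC, weak FDC, straight FDC and asymptotic property C:*

* *(a) the commutator subgroup of the topological full group of any infinite minimal $\mathbb Z$-subshift;*
* *(b) the simple torsion groups of intermediate growth of [N2, Theorem 1.2];*
* *(c) the finitely presented simple amenable group of the preprint [OAI].*

Indeed, each is the alternating full group of a minimal action on the Cantor set. For (b) and (c) this is their definition, and for (a) see [N1, §4]. The groups in (a) are finitely generated by [Ma, Theorem 5.4] and amenable by [JM, Theorem A].

Amenable groups have property A, so this answers Questions 1 and 2. It also has a dynamical consequence. By [GWY, Appendix A], finite dynamical complexity implies amenability, and a group $G$ has FDC if and only if its action on $\beta G$ has finite dynamical complexity. Hence there are free amenable actions on compact spaces without finite dynamical complexity.

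**Theorem B.** *Let $G$ be a group of type $FP_\infty$ over $\mathbb Q$ that contains, for every $d$, a direct product of $d$ infinite finitely generated groups. Then $G$ is indecomposable. In particular, Thompson's groups $F$, $T$ and $V$ are indecomposable.*

We do not decide whether Grigorchuk's own groups have FDC, or whether $F$ has property A.

### Method

The starting point is the principle behind Oyono-Oyono's paper [OO], which goes back to Yu and to [GTY1, GWY]. A decomposition at a given scale yields Mayer–Vietoris exactness for data of smaller propagation. Homological information can therefore be carried through a chain of decompositions, one step at a time.

In [OO] this proves isomorphisms in operator $K$-theory. We apply it to chain complexes whose propagation is finite in each degree, and obtain an obstruction to decomposability. Theorem B follows at once. It is a coarse analogue of Kropholler's theorem on hierarchically decomposable groups of type $FP_\infty$ [Kr].

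Theorem A needs more work, since the groups in (a) are not even finitely presented. We build a substitute for a resolution of finite type. Its main ingredient is a complex of stacks modelled on Brown's treatment of Houghton's groups [Br2].

### Conventions

All chain complexes are over $\mathbb Q$, non-negatively graded and augmented. **All chain maps preserve augmentations.** We write $C_{\le k}$ for the part of $C$ in degrees at most $k$.

We use the standard *comparison lemma* [Br1, I.7] in the following form. Let $E$ be a complex of free $\mathbb QW$-modules. Let $Z$ be a complex of $\mathbb QW$-modules with surjective augmentation and $\tilde H_j(Z)=0$ for $j<k$, where $k\le\infty$. Then there is a $W$-equivariant chain map $E_{\le k}\to Z$.

## 2. An obstruction to decomposition

A *controlled complex* over a metric space $X$ is a complex $C$ with a $\mathbb Q$-basis in each degree, and a nonempty *support* $|b|\subseteq X$ for each basis element $b$, such that:

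* $|b'|\subseteq|b|$ whenever $b'$ occurs in $\partial b$;
* there are numbers $0<r_0\le r_1\le\cdots$ with $\operatorname{diam}|b|\le r_p$ for all $b$ of degree $p$.

No exactness is assumed.

Given an indexed cover $(U_t)_{t\in T}$ of $X$ and a subset $B\subseteq X$, let $\mathcal N(B)$ be the nerve of the restricted cover. Its simplices are the finite nonempty sets $\sigma\subseteq T$ with $B\cap\bigcap_{t\in\sigma}U_t\neq\emptyset$. A chain map $\phi$ from $C$ to the oriented simplicial chains $C_*(\mathcal N(X))$ is *carried* if $\phi(b)\in C_*(\mathcal N(|b|))$ for every basis element $b$.

**Lemma 2.1.** *Let $C$ be a controlled complex over $X$, and put $\rho(m)=2(r_0+\dots+r_m)$. If a chain (1) exists for this $\rho$, then $X$ has a uniformly bounded cover of multiplicity at most $c_1\cdots c_n$ that admits a carried chain map $C\to C_*(\mathcal N(X))$.*

*Proof.* Put $m_0=1$, $m_i=c_1\cdots c_i$ and $\lambda_i=\rho(m_i)/2$. Since $m_i>m_{i-1}$,
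$$\lambda_i\ge\lambda_{i-1}+r_{m_i}.$$

*The covers.* Index the pieces of the successive decompositions by a rooted tree with levels $T_0=\{*\},T_1,\dots,T_n$ and parent map $\mu$. Thus $X_*=X$, and for $u\in T_{i-1}$ the piece $X_u$ is the union of the pieces $X_t$ of its children. These children have $c_i$ colours, and two children of the same colour have pieces at distance $>2\lambda_i$.

Define $U_*=X$ and
$$
U_t=U_{\mu(t)}\cap\{x: d(x,y)\le\lambda_i\text{ for some }y\in X_t\}\qquad(t\in T_i).
$$
Siblings of the same colour give disjoint sets. By induction, $(U_t)_{t\in T_i}$ is a cover of multiplicity at most $m_i$, so its nerve $\mathcal N_i(X)$ has dimension less than $m_i$. The last cover is uniformly bounded.

*The Mayer–Vietoris step.* Since $U_t\subseteq U_{\mu(t)}$, the parent map gives simplicial maps $\mu:\mathcal N_i(B)\to\mathcal N_{i-1}(B)$. We claim:

> If $B\ne\emptyset$ and $\operatorname{diam}B\le r_{m_i}$, then $\mu_\#:C_*(\mathcal N_i(B))\to C_*(\mathcal N_{i-1}(B))$ is surjective and its kernel has zero homology.

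Let $u$ be a vertex of $\mathcal N_{i-1}(B)$. Choose $x\in B\cap U_u$, then $y\in X_u$ with $d(x,y)\le\lambda_{i-1}$, and then a child $s(u)$ with $y\in X_{s(u)}$. Every point of $B$ is within $\lambda_i$ of $y$. Hence
$$B\cap U_u\subseteq U_{s(u)}.$$
It follows that $s:\mathcal N_{i-1}(B)\to\mathcal N_i(B)$ is simplicial, and $\mu s=\mathrm{id}$.

We also have $B\cap U_t\subseteq U_{s\mu(t)}$ for every vertex $t$ of $\mathcal N_i(B)$. So $\sigma\cup s\mu(\sigma)$ is a simplex whenever $\sigma$ is, and $s\mu$ is contiguous to the identity. Thus $\mu_\#$ is a surjective chain homotopy equivalence, which proves the claim.

*Lifting.* The nerve $\mathcal N_0(X)$ is a point, and the augmentation gives a carried map $\phi_0$. Suppose $\phi_{i-1}$ is given. We construct a carried map $\phi_i$ in degrees $p\le m_i$, with $\mu_\#\phi_i=\phi_{i-1}$, by induction on $p$.

Let $b$ be a basis element of degree $p\le m_i$. The claim applies to $B=|b|$. Choose $y\in C_p(\mathcal N_i(B))$ with $\mu_\#y=\phi_{i-1}(b)$. If $p=0$, set $\phi_i(b)=y$.

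If $p>0$, the first support condition gives $\phi_i(\partial b)\in C_{p-1}(\mathcal N_i(B))$. Then $\phi_i(\partial b)-\partial y$ is a cycle in the kernel described in the claim. It therefore equals $\partial z$ for some $z$ in that kernel. Set $\phi_i(b)=y+z$.

Since $\dim\mathcal N_i(X)<m_i$, the map $\phi_i$ vanishes in degree $m_i$. Extending it by zero in higher degrees therefore gives a carried chain map on all of $C$. The map $\phi_n$ is the one required. ∎

**Proposition 2.2.** *Let $G$ be a countable group, and let $C$ be a complex of free $\mathbb QG$-modules, finitely generated in each degree. Suppose that for every $d\ge1$ there are*

* *a subgroup $H=H_1\times\dots\times H_d\le G$ with each $H_j$ infinite and finitely generated, and*
* *an $H$-equivariant chain map $\alpha:C_*(\Gamma_1\times\dots\times\Gamma_d)\to C$ on cellular chains, where $\Gamma_j$ is the Cayley graph of $H_j$ for some finite generating set.*

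*Then $G$ is indecomposable.*

*Proof.* Choose a finite $\mathbb QG$-basis in each degree. For its elements $b$, define inductively
$$|b|=\{1\}\cup\bigcup\{g|b'| : gb'\text{ occurs in }\partial b\},$$
and put $|gb|=g|b|$. These sets are finite, and there are finitely many of them in each degree up to translation. So $C$ is a controlled complex over $G$.

Take $\rho$ from Lemma 2.1, and suppose a chain (1) exists. We obtain a cover $(U_t)$ by sets of diameter at most some $\delta$, of multiplicity at most some $d$, and a carried map $\phi:C\to C_*(\mathcal N(G))$. Take $H$ and $\alpha$ for this $d$. We derive a contradiction by a chain-level form of Lebesgue's covering theorem.

*A large cube.* The product of Cayley graphs has vertex set $H$ and finitely many $H$-orbits of cells. So there is $L$ such that, for every cell $e$ and every vertex $v$ of $e$, all basis elements occurring in $\alpha(e)$ have support within distance $L$ of $v$.

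Put $H^j=\prod_{l\ne j}H_l$. The cosets $gH^j$ with $g\in H_j$ are disjoint and infinite in number. Choose $g_j\in H_j$ so that $g_jH^j$ misses the finite closed ball of radius $\delta+2L$ about $1$. For $x,y\in H^j$,
$$d(x,g_jy)=d(1,g_jx^{-1}y)>\delta+2L.$$
Let $Y_j^0$ and $Y_j^1$ be the $L$-neighbourhoods of $H^j$ and $g_jH^j$. No $U_t$ meets both.

Give $[0,1]^d$ the cell structure whose cells are its faces. An edge path from $1$ to $g_j$ defines a chain map $C_*([0,1])\to C_*(\Gamma_j)$. The tensor product of these maps is a chain map
$$\iota:C_*([0,1]^d)\to C_*(\Gamma_1\times\dots\times\Gamma_d).$$
If a face $\kappa$ lies in the facet $\{x_j=\varepsilon\}$, then every basis element occurring in $\alpha\iota(\kappa)$ has support in $Y_j^\varepsilon$.

*A map back to the cube.* For a simplex $\sigma$ of $\mathcal N(G)$, define a face $\kappa_\sigma$ of $[0,1]^d$ by imposing the equation $x_j=\varepsilon$ whenever all the sets $U_t$ with $t\in\sigma$ meet $Y_j^\varepsilon$. These equations are consistent, so $\kappa_\sigma$ is nonempty. Also, $\sigma'\subseteq\sigma$ implies $\kappa_{\sigma'}\subseteq\kappa_\sigma$. Faces are acyclic, so the acyclic carrier theorem gives a chain map
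$$\theta:C_*(\mathcal N(G))\to C_*([0,1]^d),\qquad\theta(\sigma)\in C_*(\kappa_\sigma).$$

Let $\chi=\theta\phi\alpha\iota$. Suppose $\sigma$ occurs in $\phi\alpha\iota(\kappa)$. As $\phi$ is carried, $\sigma$ is a simplex of $\mathcal N(Y_j^\varepsilon)$ for every facet $\{x_j=\varepsilon\}$ containing $\kappa$. Hence $\kappa_\sigma\subseteq\kappa$.

It follows that $\chi(\kappa)$ is a scalar multiple of $\kappa$. For vertices the scalar is $1$, because augmentations are preserved. By induction on dimension it is always $1$, since $\partial\chi(\kappa)=\chi(\partial\kappa)=\partial\kappa\ne0$.

Thus $\chi$ is the identity. But in degree $d$ it factors through $C_d(\mathcal N(G))=0$, a contradiction. ∎

**Proof of Theorem B.** Let $C$ be a free resolution of $\mathbb Q$ over $\mathbb QG$ that is finitely generated in each degree. The maps $\alpha$ exist by the comparison lemma, so Proposition 2.2 applies. The group $F$ is of type $FP_\infty$ and contains $\mathbb Z^d$ for every $d$ [BG]. The groups $T$ and $V$ contain $F$. ∎

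## 3. Alternating full groups

From now on, $\mathfrak G$ is a minimal étale groupoid of germs on a Cantor set $\Omega$. All bisections are compact and open, and we regard them as homeomorphisms between clopen sets.

A *tower* is a finite family $(\tau_z)_{z\in\Pi}$ of bisections with a common nonempty domain and pairwise disjoint images, called its *levels*. The group $\operatorname{Sym}(\Pi)$ acts on $\Omega$ by $\pi\circ\tau_z=\tau_{\pi(z)}$, fixing all points outside the levels.

For a clopen set $U$, let $\mathsf A(U)$ be the group generated by the even permutations of all towers with levels in $U$. This is the group $\mathsf A(\mathfrak G|_U)$ of [N1]. Put $G=\mathsf A(\Omega)=\mathsf A(\mathfrak G)$. The following facts are immediate:

* $\mathsf A(U)\le\mathsf A(V)$ if $U\subseteq V$;
* $g\mathsf A(U)g^{-1}=\mathsf A(gU)$ for $g\in G$;
* the groups of pairwise disjoint clopen sets generate their direct product.

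**Lemma 3.1.** *Let $(V_z)_{z\in\Pi}$ be a finite family of nonempty clopen sets, with repetitions allowed. There are pairwise disjoint nonempty clopen sets $D_z\subseteq V_z$ and an embedding $\operatorname{Sym}(\Pi)\le G$ such that $\pi D_z=D_{\pi(z)}$, and each transposition $(z\ z')$ lies in $\mathsf A(D_z\cup D_{z'})$.*

*Proof.* Fix an orbit. By minimality it meets each $V_z$ in an infinite set. Choose two of its points in each $V_z$, with all chosen points distinct. Take germs from one base point to these points and restrict them to a small common domain. This gives a tower indexed by $\Pi\times\{0,1\}$ whose levels $(z,0)$ and $(z,1)$ lie in $V_z$.

Let $D_z$ be the union of these two levels, and let $\operatorname{Sym}(\Pi)$ act on the first index. A transposition then acts as an even permutation of four levels. ∎

We use one theorem of Nekrashevych. A groupoid is *expansive* if it has a finite symmetric set of bisections whose finite products form a basis of its topology. By [N1, Theorem 1.2], *an expansive étale groupoid on a Cantor set, all of whose orbits are infinite, has a finitely generated alternating full group.*

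**Lemma 3.2.** *If $G$ is finitely generated, then $\mathsf A(U)$ is infinite and finitely generated for every nonempty clopen set $U$.*

*Proof.* The set $U$ contains towers with arbitrarily many levels, so $\mathsf A(U)$ is infinite. The orbits of $\mathfrak G|_U$ are infinite. It remains to show that $\mathfrak G|_U$ is expansive.

We first show that $\mathfrak G$ is expansive. A germ with distinct source and range is a germ of a $3$-cycle of some tower, and every other germ is a product of two such germs. So every element of $\mathfrak G$ is a germ of an element of $G$.

Fix a clopen set $V\neq\emptyset,\Omega$. Given $x\ne y$, a $3$-cycle of a small tower fixes $y$ and moves $x$ into whichever of $V$ and $\Omega\setminus V$ does not contain $y$. So the $G$-translates of these two sets separate points. By compactness, their finite intersections form a basis of $\Omega$.

Let $\mathcal S$ consist of a finite symmetric generating set of $G$ and the identity maps of $V$ and $\Omega\setminus V$. By the last two paragraphs, the products of elements of $\mathcal S$ form a basis of $\mathfrak G$.

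By minimality and compactness, there are bisections $\eta_0=\mathrm{id}_U,\eta_1,\dots,\eta_l$ whose domains partition $\Omega$ and whose images lie in $U$. Let $O$ be a neighbourhood of a germ $\gamma\in\mathfrak G|_U$. Write $\gamma=\gamma_1\cdots\gamma_n$ with $\gamma_j\in S_j\in\mathcal S$ and $S_1\cdots S_n\subseteq O$. Put $i_0=0$, and choose $i_j$ so that the domain of $\eta_{i_j}$ contains the source of $\gamma_j$. Then $i_n=0$ and
$$\gamma\in\prod_{j=1}^n\eta_{i_{j-1}}S_j\eta_{i_j}^{-1}\subseteq O.$$
So the finitely many bisections $\eta_iS\eta_j^{-1}$, with $S\in\mathcal S$, show that $\mathfrak G|_U$ is expansive. ∎

We assume from now on that $G$ is finitely generated.

## 4. Gates and stacks

We use the following construction several times. Suppose we have a set of *states* and a set of *moves*, each move $x$ being a partially defined map $v\mapsto vx$ on states. Suppose also that some pairs of distinct moves are declared *independent*. We require that if independent moves $x,y$ are both available at $v$, then $vxy$ and $vyx$ are defined and equal.

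The associated *cubical chain complex* is spanned in degree $p$ by symbols $[v;x_1,\dots,x_p]$, alternating in the $x_l$. Here the $x_l$ are pairwise independent moves available at $v$. Each $[v]$ has augmentation $1$, and
$$
\partial[v;x_1,\dots,x_p]=\sum_{l=1}^p(-1)^{l-1}\Big([vx_l;x_1,\dots,\widehat{x_l},\dots,x_p]-[v;x_1,\dots,\widehat{x_l},\dots,x_p]\Big). \tag{2}
$$

### Gates

A *layout* is a finite family $\mathbf B=(B_j)_{j\in J}$ of pairwise disjoint nonempty clopen sets, called *registers*. For a two-element set $e\subseteq J$, put $B_e=\bigcup_{j\in e}B_j$.

A *gate* is a pair $(\gamma,e)$ with $\gamma\in\mathsf A(B_e)$. Gates $(\gamma,e)$ and $(\gamma',e')$ are *independent* if $e\cap e'=\emptyset$. In that case $\gamma$ and $\gamma'$ commute.

For a finite set $\mathcal M$ of gates, let $W(\mathcal M)$ be the right-angled Artin group generated by $\mathcal M$ in which independent gates commute. The rule $(\gamma,e)\mapsto\gamma$ defines a homomorphism $W(\mathcal M)\to G$, written $w\mapsto\bar w$.

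Let the gates act as moves by right multiplication. With state set $W(\mathcal M)$ we get a complex $E(\mathcal M)$, and with state set $G$ we get a complex $K(\mathcal M)$.

The complex $E(\mathcal M)$ is the cellular chain complex of the universal cover of the Salvetti complex, which is contractible [Ch]. So it is a free resolution of $\mathbb Q$ over $\mathbb QW(\mathcal M)$. Moreover,
$$K(\mathcal M)=\mathbb QG\otimes_{\mathbb QW(\mathcal M)}E(\mathcal M)$$
is a complex of finitely generated free $\mathbb QG$-modules.

Call $\mathcal M$ *full* if, for each $e$, the elements $\gamma$ with $(\gamma,e)\in\mathcal M$ generate $\mathsf A(B_e)$. By Lemma 3.2, every layout has a finite full set of gates.

**Lemma 4.1.** *Let $\mathcal M$ and $\mathcal M''$ be finite sets of gates for the same layout, with $\mathcal M$ full. There is a $G$-equivariant chain map $K(\mathcal M'')\to K(\mathcal M)$.*

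*Proof.* Send each $(\gamma,e)\in\mathcal M''$ to a word representing $\gamma$ in the gates of $\mathcal M$ with the same pair $e$. This respects the commutation relations. So it defines a homomorphism $W(\mathcal M'')\to W(\mathcal M)$ compatible with the maps to $G$. The comparison lemma gives a $W(\mathcal M'')$-equivariant chain map $E(\mathcal M'')\to E(\mathcal M)$. Compose it with the natural map $E(\mathcal M)\to K(\mathcal M)$ and extend scalars to $\mathbb QG$. ∎

### Stacks

Fix $k\ge1$ and a set $Q$ of $k+1$ *stacks*. Let $I$ be a finite, possibly empty, set of *tokens*.

A *stack state* is a tuple $\mathbf u=(u_a)_{a\in Q}$ of words in $I$ in which each token occurs at most once altogether. Tokens that do not occur are *free*, and $f(\mathbf u)$ is their number.

The *push* $(i,a)$ is available when $i$ is free, and appends $i$ to $u_a$. Two pushes are independent if they have different tokens and different stacks. Pushes decrease $f$, so the states with $f\le m$ give a cubical chain complex, which we call $\operatorname{St}(I,m)$.

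**Lemma 4.2.** *If $m\ge2k$, then $\operatorname{St}(I,m)\neq0$ and $\tilde H_j(\operatorname{St}(I,m))=0$ for $j<k$, whatever the size of $I$.*

*Proof.* All tokens can be put on one stack, so the complex is nonzero.

Consider the product of $k+1$ copies of the rooted tree of words in $I$. Then $\operatorname{St}(I,\infty)$ is the chain complex of the subcomplex formed by those cubes whose vertex farthest from the root is a stack state. Sliding all coordinates towards the root preserves this subcomplex, so it is contractible.

In the quotient $\operatorname{St}(I,f)/\operatorname{St}(I,f-1)$, the terms $[vx_l;\dots]$ of (2) vanish. So this quotient is a direct sum, over the states with exactly $f$ free tokens, of copies of the augmented chain complex of $\Delta_{k+1,f}$, shifted up by one degree. Here $\Delta_{q,f}$ is the chessboard complex, whose simplices are the nonempty partial matchings between a $q$-set and an $f$-set.

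By [BLVŽ], $\Delta_{q,f}$ is $(\nu-2)$-connected, where $\nu=\min\{q,f,\lfloor(q+f+1)/3\rfloor\}$. For $f\ge2k+1$, the complex $\Delta_{k+1,f}$ is therefore $(k-1)$-connected, and the quotient has no homology in degrees $\le k$.

It follows that $\operatorname{St}(I,\infty)/\operatorname{St}(I,m)$ has no homology in degrees $\le k$. The long exact sequence gives the result. ∎

## 5. Simulating many registers by few

The next proposition is the main step. Up to degree $k$, a layout with $5k+1$ registers can simulate a layout with arbitrarily many smaller registers. The small registers are stored on $k+1$ stacks, and are moved to one of $4k$ work registers when a gate acts on them.

**Proposition 5.1.** *Let $k\ge1$. Let $\mathbf B$ be a layout with $5k+1$ registers and $\mathcal M$ a finite full set of gates for it. For every $N\ge1$ there is a layout $\mathbf B'$ with $N$ registers such that, for every finite set $\mathcal M'$ of gates for $\mathbf B'$, there is a $G$-equivariant chain map*
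$$K(\mathcal M')_{\le k}\to K(\mathcal M).$$

*Proof.* **Step 1: the new layout.** Split the index set of $\mathbf B$ as $Q\sqcup P$, with $|Q|=k+1$ and $|P|=4k$. Define the set of *slots*
$$\Pi=(Q\times\{1,\dots,N\})\sqcup P.$$
Lemma 3.1 gives disjoint clopen sets $D_{(a,h)}\subseteq B_a$ for $a\in Q$, and $D_b\subseteq B_b$ for $b\in P$. It also gives an embedding $\operatorname{Sym}(\Pi)\le G$.

Fix an $N$-element subset $I\subseteq\Pi$, call its elements tokens, and put $\mathbf B'=(D_i)_{i\in I}$. Given $\mathcal M'$, write $W'=W(\mathcal M')$ and $E'=E(\mathcal M')$.

**Step 2: an intermediate complex.** Let $Z$ be the cubical chain complex whose states are the pairs $(w,\mathbf u)$, where $w\in W'$ and $\mathbf u$ is a stack state with $f(\mathbf u)\le4k$. There are two kinds of moves.

* A push acts on $\mathbf u$ as before and leaves $w$ unchanged.
* A gate $x=(\gamma,e)\in\mathcal M'$ is available when both tokens of $e$ are free. It sends $(w,\mathbf u)$ to $(wx,\mathbf u)$.

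Two moves are independent if they have no token and no stack in common. The group $W'$ acts on $Z$ by left multiplication on $w$. We claim that
$$\tilde H_j(Z)=0\qquad\text{for }j<k. \tag{3}$$

Define $\operatorname{pr}:Z\to E'$ by forgetting $\mathbf u$ in symbols that contain only gates, and sending all other symbols to zero. This is a chain map, because the images of the two faces in a push direction cancel.

Filter $Z$ by the number of gates in a symbol. The $p$-th graded piece is a direct sum of complexes $Z_c$, one for each $p$-cube $c=[w;x_1,\dots,x_p]$ of $E'$. Let $I_c$ be the set of $2p$ tokens used by the gates of $c$. In $Z_c$ these tokens are free and are not pushed. So, up to the sign of the differential,
$$Z_c\cong\operatorname{St}(I\setminus I_c,\ 4k-2p)\quad\text{shifted up by }p,$$
where the right side is zero if $2p>4k$. The map $\operatorname{pr}:Z_c\to\mathbb Qc$ is the augmentation.

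If $p\le k$, then $4k-2p\ge2k$. By Lemma 4.2, the map $Z_c\to\mathbb Qc$ is then onto, and its kernel has no homology in degrees $<k$. If $p>k$, then $Z_c$ vanishes in degrees $\le k$.

The filtration is finite. Hence $\operatorname{pr}$ is onto in degrees $\le k$, and $H_j(\ker\operatorname{pr})=0$ for $j<k$.

Now let $z$ be a reduced cycle of $Z$ of degree $j<k$. Since $E'$ is a resolution, $\operatorname{pr}z=\partial\operatorname{pr}y$ for some $y\in Z_{j+1}$. Then $z-\partial y$ is a cycle of $\ker\operatorname{pr}$, and so is a boundary. This proves (3).

By the comparison lemma there is a $W'$-equivariant chain map
$$E'_{\le k}\to Z. \tag{4}$$

**Step 3: realising the moves by gates for $\mathbf B$.** Think of $\pi\in\operatorname{Sym}(\Pi)$ as putting the object $\pi(z)$ in the slot $z$. For a stack state $\mathbf u$ with $f(\mathbf u)\le4k$, let $\mathcal P(\mathbf u)$ be the set of permutations $\pi$ such that:

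* $\pi(a,h)$ is the $h$-th letter of $u_a$, for all $a\in Q$ and $1\le h\le|u_a|$;
* $\pi^{-1}(i)\in P$ for every free token $i$.

This set is nonempty because $f(\mathbf u)\le|P|$.

For $\pi\in\mathcal P(\mathbf u)$ and a move $x$ available at $\mathbf u$, define a gate $x^\pi$ for $\mathbf B$ as follows.

* If $x=(\gamma,\{i,j\})\in\mathcal M'$, let $b=\pi^{-1}(i)$ and $b'=\pi^{-1}(j)$. Put
$$x^\pi=(\pi^{-1}\gamma\pi,\ \{b,b'\}).$$
This is a gate because $\pi^{-1}\gamma\pi\in\mathsf A(D_b\cup D_{b'})\le\mathsf A(B_b\cup B_{b'})$.

* If $x$ is the push $(i,a)$, let $b=\pi^{-1}(i)$ and $z=(a,|u_a|+1)$. The slot $z$ exists because $i$ is free, so that $|u_a|<N$. Put
$$x^\pi=((b\ z),\ \{b,a\}).$$
This is a gate because $(b\ z)\in\mathsf A(D_b\cup D_z)\le\mathsf A(B_b\cup B_a)$.

Distinct free tokens occupy distinct elements of $P$. So independent moves give independent gates. Let $\mathcal M''$ be the finite set of all the gates $x^\pi$. Define $\Phi:Z\to K(\mathcal M'')$ by
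$$
\Phi[(w,\mathbf u);x_1,\dots,x_p]=\frac1{|\mathcal P(\mathbf u)|}\sum_{\pi\in\mathcal P(\mathbf u)}[\bar w\pi;x_1^\pi,\dots,x_p^\pi].
$$
This map is $W'$-equivariant and preserves augmentations.

We check that $\partial\Phi=\Phi\partial$ by comparing the terms of (2). The terms in which the state is unchanged agree by definition. It remains to compare the terms in which a move $x_l$ is applied.

*Suppose $x_l=(\gamma,e)$ is a gate.* Then $\mathbf u$ is unchanged, and
$$\bar w\pi\cdot\pi^{-1}\gamma\pi=\overline{wx_l}\,\pi.$$
So the terms agree for each $\pi$ separately.

*Suppose $x_l=(i,a)$ is a push,* leading from $\mathbf u$ to $\mathbf u'$. Let $z=(a,|u_a|+1)$. For $\pi\in\mathcal P(\mathbf u)$, put $b=\pi^{-1}(i)$ and $\pi'=\pi\cdot(b\ z)$. Applying $x_l^\pi$ to $\bar w\pi$ gives $\bar w\pi'$.

The conditions defining $\mathcal P(\mathbf u)$ place every token in a slot other than $z$, so $\pi(z)\notin I$. Thus passing from $\pi$ to $\pi'$ moves $i$ to the slot $z$ and moves no other token. Hence $\pi'\in\mathcal P(\mathbf u')$. The other moves of the symbol involve neither $i$ nor $a$, so $x_m^{\pi'}=x_m^\pi$ for $m\ne l$.

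Finally, the preimages of a given $\pi'\in\mathcal P(\mathbf u')$ under $\pi\mapsto\pi'$ are exactly the permutations $\pi'\cdot(b\ z)$ with $b\in P$ and $\pi'(b)\notin I$. Their number is $4k-f(\mathbf u')\geq 1$, which does not depend on $\pi'$. So $\pi\mapsto\pi'$ takes the uniform probability measure on $\mathcal P(\mathbf u)$ to the uniform probability measure on $\mathcal P(\mathbf u')$. The averaged terms therefore agree, and $\Phi$ is a chain map.

**Step 4: conclusion.** Compose (4), $\Phi$ and the map of Lemma 4.1. This gives a $W'$-equivariant chain map
$$E'_{\le k}\to Z\to K(\mathcal M'')\to K(\mathcal M).$$
Extending scalars to $\mathbb QG$ gives the required map. ∎

## 6. Proof of Theorem A

Start with any layout $\mathbf B^1$ with six registers. Apply Proposition 5.1 repeatedly, with $N=5k+6$ at stage $k$. We obtain layouts $\mathbf B^k$ with $5k+1$ registers, finite full sets of gates $\mathcal M_k$, complexes $K^k=K(\mathcal M_k)$, and $G$-equivariant chain maps
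$$\psi_k:K^{k+1}_{\le k}\to K^k\qquad(k\ge1).$$
Let $K^0$ be $\mathbb QG$ in degree zero, and let $\psi_0$ be the identity of $\mathbb QG$.

We assemble a single complex $C$ by taking the degree $k$ part of the $k$-th complex:
$$C_k=K^k_k,\qquad\partial^C=\psi_k\circ\partial:\ K^{k+1}_{k+1}\to K^{k+1}_k\to K^k_k.$$
The augmentation of $C_0=\mathbb QG$ vanishes on boundaries, and
$$(\partial^C)^2=\psi_{k-1}\partial\psi_k\partial=\psi_{k-1}\psi_k\partial\partial=0.$$
So $C$ is a complex of free $\mathbb QG$-modules, finitely generated in each degree.

Fix $d\ge1$. For $j\le d$, define
$$\beta_j=\psi_j\psi_{j+1}\cdots\psi_{d-1}:K^d_j\to C_j,$$
with $\beta_d$ the identity. Each factor is defined in degree $j$. For $j<d$,
$$\partial^C\beta_{j+1}=\psi_j\,\partial\,\psi_{j+1}\cdots\psi_{d-1}=\beta_j\partial.$$
Thus $\beta:K^d_{\le d}\to C$ is a $G$-equivariant chain map.

Choose $d$ disjoint pairs $e_1,\dots,e_d$ among the $5d+1$ indices of $\mathbf B^d$, and put $H_j=\mathsf A(B^d_{e_j})$. By Lemma 3.2 these groups are infinite and finitely generated. They generate their direct product $H$.

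Since $\mathcal M_d$ is full, its gates with pair $e_j$ give a finite generating set of $H_j$. Let $\Gamma_j$ be the corresponding Cayley graph. The symbols $[h;x_1,\dots,x_p]$ with $h\in H$, whose gates have pairs among $e_1,\dots,e_d$, span a subcomplex of $K^d_{\le d}$. This subcomplex is $C_*(\Gamma_1\times\dots\times\Gamma_d)$.

Restricting $\beta$ to it gives the map $\alpha$ required in Proposition 2.2. The complex $C$ does not depend on $d$, so that proposition shows that $G$ is indecomposable. ∎
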